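\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cX}{\mathcal X}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Uniqueness and exact multiplicity in convex planar domains]{Uniqueness for the $p$-Laplacian Lane--Emden problem and exact multiplicity for its concave-convex perturbation in convex planar domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $-\Delta_pu=u^{\gamma-1}$ has exactly one positive Dirichlet solution in every bounded convex planar domain, for all $p>1$ and all $p<\gamma<p^*$. This is the planar uniqueness conjecture for the $p$-Laplacian, recently settled for $p=2$. When the boundary is smooth and positively curved, we also prove that the concave-convex problem $-\Delta_pu=\lambda u^{q-1}+u^{\gamma-1}$ has exactly two positive solutions for small $\lambda>0$, namely the two minimizers over the Nehari manifold.
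\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^2$ be a bounded convex domain. We want to count the positive solutions of
\begin{equation}\label{P}\tag{$P_\lambda$}
-\Delta_pu=\lambda u^{q-1}+u^{\gamma-1}\ \text{ in }\Omega,\qquad u\in W_0^{1,p}(\Omega),
\end{equation}
where $\lambda\ge0$ and $1<q<p<\gamma<p^*$. Here $p^*=2p/(2-p)$ for $p<2$ and $p^*=\infty$ for $p\ge2$. These solutions are critical points of
$$
\Phi_\lambda(u)=\frac1p\int|\nabla u|^p-\frac\lambda q\int|u|^q-\frac1\gamma\int|u|^\gamma .
$$
Two exponents occur throughout:
$$
k=\frac{\gamma-p}{p},\qquad m=\frac\gamma k=p\Big(1+\frac1k\Big)>2 .
$$
A \emph{ground state} of $\Omega$ is a positive solution of $(P_0)$ which minimizes $\|\nabla u\|_p/\|u\|_\gamma$. We call a convex domain \emph{regular} if its boundary is $C^{2,\alpha}$ for some $\alpha>0$ and has positive curvature.

\begin{thm}\label{THM}
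Let $\Omega\subset\R^2$ be a bounded convex domain and $1<q<p<\gamma<p^*$.
\begin{description}
\item[(i)] Problem $(P_0)$ has exactly one positive solution $U$. It has exactly one critical point, and the Hessian of $U^{-k}$ is positive definite at all other points.
\item[(ii)] If $\Omega$ is regular, there is $\lambda_0>0$ such that \eqref{P} has exactly two positive solutions $u_\lambda,w_\lambda$ for $0<\lambda<\lambda_0$. They minimize $\Phi_\lambda$ over the two components of the Nehari manifold. As $\lambda\downarrow0$, $u_\lambda\to0$ and $w_\lambda\to U$ in $C^1(\overline\Omega)$.
\end{description}
\end{thm}

Two positive solutions of \eqref{P} were found by Ambrosetti, Brezis and Cerami \cite{ABC} for $p=2$, and by Garc\'ia Azorero, Peral and Manfredi \cite{GPM} for $p>1$. Il'yasov \cite{Il} obtained them as minimizers over the Nehari manifold. Silva and Macedo \cite{SM} allowed a sign-changing weight, continued the two minimizers past the extremal value of that method, and described the small branch as $\lambda\downarrow0$. These methods give lower bounds for the number of solutions. The exact number was found in balls for $p=2$; see Tang \cite{Ta}. In other domains, even for small $\lambda$, the count depends on the uniqueness problem for $(P_0)$.

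For $p=2$, Dancer \cite{Da} showed that uniqueness for $(P_0)$ can fail in nonconvex domains and conjectured that it holds in convex ones. Lin \cite{Lin} proved uniqueness and power concavity of planar ground states; see also \cite{BF}. The planar conjecture has just been proved by Chen, Luo, Peng, Zhong and Zhou \cite{CL} for smooth convex domains, and by Bartolucci, Cosentino, Dutta and Thizy \cite{BC} for all convex domains. For $p\ne2$, uniqueness is known in balls \cite{AY}, for ground states when $\gamma$ is close to $p$ \cite{BL}, and for the limiting extremal problem $\gamma=\infty$ \cite{HL}. To our knowledge, Theorem \ref{THM} is new for every $p\ne2$. We do not treat higher dimensions or weights, and we do not prove that (ii) holds up to the existence threshold.

The overall scheme comes from \cite{BC,CL}. One finds a ground state with the same boundary flux as a given solution, fits dilates and translates of it to the solution as in \cite{GM,Mi}, and counts indices. The approximation on annuli and the tilting of the flux in Section 4 come from \cite{BC}. Both papers rely on Lin's theorems and on a Cauchy--Riemann inequality, and for $p\neq2$ we need substitutes for these. We derive power concavity from the second variation with respect to the function and the domain together. We cross the critical set, where the equation degenerates, by a local regularization that keeps the dilation invariance. Uniqueness among ground states then comes out of the same index argument.

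Section 2 develops the comparison of a solution with a power concave one. Section 3 constructs ground states with prescribed flux. Section 4 proves uniqueness for $\lambda=0$, and Section 5 counts the solutions for small $\lambda$. Theorem \ref{THM} is proved in Section 6. The Appendix contains three auxiliary results and a table of notation. The letters $c,C$ stand for positive constants whose values may vary.

\section{Technical Results}

A solution of
\begin{equation}\label{LE}
-\Delta_pu=f(u):=u^{\gamma-1}
\end{equation}
always means a positive weak solution. We write $Z(u)=\{\nabla u=0\}$, and $d$ for the distance to the boundary. We freely use the weak comparison principle, Harnack's inequality \cite{Tr}, the $C^{1,\alpha}$ estimates \cite{To,Li} and Hopf's lemma \cite{Va}. Solutions are analytic outside $Z(u)$. A solution of $(P_0)$ is bounded. Barriers depending on the distance to a supporting line give $u\le Cd$, hence $|\nabla u|\le C$. By \cite{CM,DS},
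\begin{equation}\label{reg}
|Z(u)|=0,\qquad|\nabla u|^{p-2}\nabla u\in W^{1,2}_{\rm loc},\qquad|\nabla u|^{p-2}|D^2u|^2\in L^1_{\rm loc},
\end{equation}
and for a solution of $(P_0)$ in a regular domain the complement of $Z(u)$ is connected. By \eqref{reg}, the tensor
$$
T(u)=|\nabla u|^{p-2}\nabla u\otimes\nabla u-\Big(\frac1p|\nabla u|^p-\frac1\gamma u^\gamma\Big)I
$$
is divergence free.

Put $\nu=(\cos\theta,\sin\theta)$ and $\tau=\nu'$; primes on boundary functions denote $d/d\theta$. For a convex domain $K$, let $h_K$ be its support function and $x_K(\theta)$ the boundary point with outer normal $\nu$, which is unique for almost every $\theta$. Suppose that $K$ is regular, with curvature $\kappa$, and that $u$ solves \eqref{LE} near $\partial K$ and vanishes on it. Then $u$ is $C^{2,\alpha}$ up to $\partial K$ for some $\alpha>0$, $g=-u_\nu>0$, and on $\partial K$
\begin{equation}\label{bd}
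u_{\tau\tau}=-\kappa g,\qquad u_{\nu\tau}=-\kappa g',\qquad(p-1)u_{\nu\nu}=\kappa g .
\end{equation}
The \emph{flux measure} of $u$ is $d\mu_u=\frac{p-1}p\,g^p\kappa^{-1}d\theta$. For vector fields $\xi$ supported where the equation holds, $\mu=\mu_u$ satisfies
\begin{equation}\label{stress}
\int_KT(u):D\xi=\int\xi(x_K(\theta))\cdot\nu\,d\mu .
\end{equation}

The \emph{copies} $u_{s,a}(x)=s^{-1/k}u((x-a)/s)$, with $s>0$ and $a\in\R^2$, also solve \eqref{LE}, and have flux measure $s^{1-m}\mu_u$. We always write $v=u^{-k}$ and $V=U^{-k}$. In this variable the copies are $s\,v((x-a)/s)$. For $\e\ge0$,
$$
\frac1p\big(\e^2u^{2k+2}+|\nabla u|^2\big)^{p/2}-\frac{u^\gamma}\gamma=v^{-m}\mathcal H_\e(\nabla v),\qquad\mathcal H_\e(y)=\frac1p\Big(\e^2+\frac{|y|^2}{k^2}\Big)^{p/2}-\frac1\gamma .
$$
The Euler--Lagrange equation of this integrand is
\begin{equation}\label{E}
v\,A(\nabla v):D^2v=B(\nabla v),\qquad A=D^2\mathcal H_\e,\quad B=m(y\cdot D\mathcal H_\e-\mathcal H_\e).
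\end{equation}
For $\e=0$ this is \eqref{LE}, and for every $\e$ copies of solutions are solutions. The equation is elliptic and analytic at \emph{smooth} points, meaning all points if $\e>0$ and points with $\nabla v\ne0$ if $\e=0$.

We call a solution $U$ of $(P_0)$ in a convex domain $K$ a \emph{model} if $V$ is convex and $D^2V>0$ outside $Z(U)$. In that case $Z(U)$ is compact and convex, and $K\setminus Z(U)$ is connected. Since $V\to\infty$ at $\partial K$, $\nabla V$ maps $K\setminus Z(U)$ diffeomorphically onto $\R^2\setminus\{0\}$.

\begin{prop}\label{ident}
Suppose that a solution $u$ of \eqref{LE} agrees with a model $U$ near a point of $K\setminus Z(U)$. Then they agree near any path from this point which lies in $K\setminus Z(U)$ and in the domain of $u$. If $u$ solves $(P_0)$ in $\Omega$, then $\Omega=K$ and $u=U$.
\end{prop}

\begin{proof}
The first claim is analytic continuation. In the second case a path in $K\setminus Z(U)$ cannot leave $\Omega$, since $u=U>0$ at the exit point. So $u=U$ in $K$, and $u$ vanishes on $\partial K$.
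\end{proof}

\begin{prop}\label{degen}
Let $v$ solve \eqref{E} near a smooth point $x_0$, and let $D^2v(x_0)e=0$ with $|e|=1$. Put
$$
\zeta=\alpha v+\big(e-\alpha(x-x_0)\big)\cdot\nabla v,\qquad\alpha=-e\cdot\nabla v(x_0)/v(x_0).
$$
Then $\zeta$ solves the linearization of \eqref{E}. If $\zeta\not\equiv0$ near $x_0$, then
\begin{description}
\item[(i)] $v$ is not convex near $x_0$;
\item[(ii)] if $\zeta$ is continuous on the closure of a convex domain $G\ni x_0$, the set $\{\zeta\ne0\}$ has at least three components in $\overline G$.
\end{description}
\end{prop}

\begin{proof}
The function $\zeta$ is the derivative of a family of copies, and
$\nabla\zeta=D^2v\,(e-\alpha(x-x_0))$. Thus $\zeta$ and $\nabla\zeta$ vanish at $x_0$. The first nonzero Taylor term $\pi$ of $\zeta$ has degree $n\ge2$ and is harmonic after a linear change of variables. If $v$ were convex, then $(e-\alpha(x-x_0))\cdot\nabla\zeta\ge0$, although its leading term $e\cdot\nabla\pi$ changes sign. This proves (i). Around $x_0$ there are $2n\ge4$ sectors in which $\zeta$ alternates in sign. By the Jordan curve theorem, $\{\zeta>0\}$ and $\{\zeta<0\}$ cannot both be connected.
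\end{proof}

Let $V$ solve \eqref{E} in an open set of smooth points on which $D^2V>0$ and $\nabla V$ is injective. Put $\cV=V\circ(\nabla V)^{-1}$. If $v$ solves the same equation and $\nabla v$ takes values in the range of $\nabla V$, exactly one copy of $V$ has the same value and gradient as $v$ at a given point. Its scale is
\begin{equation}\label{s}
s=v/\cV(\nabla v).
\end{equation}
Below, $G$ is bounded by finitely many disjoint piecewise $C^1$ Jordan curves, and $\deg(F,\partial G)$ is the winding number of a vector field $F$ along its oriented boundary.

\begin{prop}\label{smooth}
Let $v$ be as above in a connected open set $O$. Either $v$ is a copy of $V$ in $O$, or the following hold: $s$ has no local minimum; its critical points in $\{\nabla v\ne0\}$ are isolated; and whenever $G\Subset O$ and $\nabla s\neq0$ on $\partial G$,
\begin{equation}\label{deg}
\deg(\nabla s,\partial G)\le-\deg(\nabla v,\partial G).
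\end{equation}
\end{prop}

\begin{proof}
Let $H=D^2V\circ(\nabla V)^{-1}(\nabla v)$, $Q=D^2v-H/s$ and $\xi=H^{-1}\nabla v$. Then
$$
\nabla s=-\frac s{\cV}\,Q\xi,\qquad A:Q=0 .
$$
In particular, either $Q=0$ or $\det Q<0$.

Suppose $Q(x_0)=0$, and let $w$ be $v$ minus the copy fitted at $x_0$. If $w\equiv0$ near $x_0$, the parameters of the fitted copy are constant in $O$ by analyticity, and the first alternative holds. Otherwise the first nonzero Taylor term $\pi$ of $w$ has degree $n\ge3$ and satisfies $A(\nabla v(x_0)):D^2\pi=0$. The Hessian of a copy is a fixed smooth function of its value and gradient. Hence
$$
Q=D^2w+O(|w|+|\nabla w|)=D^2\pi+O(|x-x_0|^{n-1}).
$$
So $x_0$ is an isolated zero of $Q$, and for a fixed $e\ne0$ the field $Qe$ has index $2-n<0$ there. Since $Q$ reverses orientation and $H>0$, we get
$$
\deg(\nabla s,\partial G)=\deg(Qe,\partial G)-\deg(\xi,\partial G)\le-\deg(\nabla v,\partial G).
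$$

At such an $x_0$, the leading term of $s-s(x_0)$ is a multiple of $\xi(x_0)\cdot\nabla\pi$ if $\xi(x_0)\neq0$, and of $\pi$ otherwise. Both change sign. At any other critical point of $s$ we have $\nabla v=0$ and $\cV D^2s=-Q-sQH^{-1}Q$, so $A:D^2s<0$. Thus $s$ has no local minimum.
\end{proof}

To cross the critical set when $\e=0$ we regularize near it.

\begin{prop}\label{regul}
Let $u$ solve \eqref{LE} in an open set, with $Z(u)$ compact. If $G$ is a small enough neighborhood of $Z(u)$, then for small $\e>0$ there are solutions $v_\e$ of \eqref{E} in $G$ with these properties. They converge to $v$ in $C^1(\overline G)$, and smoothly away from $Z(u)$. The second variation of $\int v^{-m}\mathcal H_\e(\nabla v)$ at $v_\e$ is nonnegative on $H^1_0(G)$.
\end{prop}

\begin{proof}
Let $\delta$ be small and let $G'\supset Z(u)$ be a small open set on which $|\nabla u|\le\delta$. Let $\hat f(x,t)$ be the value of $f$ at the point of $[u(x)-\delta,u(x)+\delta]$ nearest to $t$, and let $\hat F$ be its primitive in $t$. Let $\sigma$ be smooth, positive, constant outside a compact interval, and equal to $t^{k+1}$ near $u(\overline{G'})$. Let $u_\e$ minimize
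$$
J_\e(w)=\int_{G'}\frac1p\big(\e^2\sigma(w)^2+|\nabla w|^2\big)^{p/2}-\hat F(x,w)\qquad\text{over }u+W_0^{1,p}(G').
$$

We claim that $u$ is the only minimizer of $J_0$. For $\phi\in W_0^{1,p}(G')$ put
$$
\mathsf e=(|\nabla u|+|\nabla\phi|)^{p-2}|\nabla\phi|^2,\qquad b=\min(|\phi|,\delta),\qquad\beta=\int_0^{|\phi|}\min(t,\delta)\,dt\ge b^2/2 .
$$
Then $J_0(u+\phi)-J_0(u)\ge c\int\mathsf e-C\int\beta$. Testing \eqref{LE} with $\beta$ gives
$$
c\int\beta\le\int|\nabla u|^{p-1}b\,|\nabla\phi| .
$$
The last integrand is at most $C\delta\,\mathsf e$ where $|\nabla\phi|\ge|\nabla u|$, and at most $C\delta^{p/2}(\beta+\mathsf e)$ elsewhere. The constants do not depend on $\delta$. Hence $\int\beta\le C(\delta+\delta^{p/2})\int\mathsf e$, and the claim follows.

Thus $u_\e\rightharpoonup u$. The local bounds of \cite{Tr,To} are uniform in $\e$, so the convergence holds in $C^1_{\rm loc}(G')$, and smoothly outside $Z(u)$. On $G\Subset G'$ the truncations are inactive for small $\e$, and we take $v_\e=u_\e^{-k}$.
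\end{proof}

For a model $U$, the function $\cV$ extends continuously by $\cV(0)=\min V$. So \eqref{s} defines a continuous function $s$ for every solution $u$ of \eqref{LE}.

\begin{prop}\label{cross}
Let $U$ be a model and let $u$ solve \eqref{LE} near $\overline G$, with $\nabla u\ne0$ on $\partial G$. Then $\min_{\overline G}s=\min_{\partial G}s$. If $\nabla s\neq0$ on $\partial G$, then \eqref{deg} holds.
\end{prop}

\begin{proof}
We first regularize the model. Apply Proposition \ref{regul} to $U$ on a small sublevel set $G_0$ of $V$, obtaining $V_\e$. We claim that $D^2V_\e>0$ in $\overline{G_0}$ for small $\e$. If not, $\det D^2V_\e$ vanishes at points $x_\e$ approaching $Z(U)$. For the functions $\zeta_\e$ of Proposition \ref{degen} we have $\alpha_\e\to0$. So, along a subsequence, $\zeta_\e\to e\cdot\nabla V$ in $C^1$ near $\partial G_0$. The curve $\partial G_0$ has positive curvature, and hence $\zeta_\e$ has exactly two zeros on it, both simple. By Proposition \ref{degen}(ii), some component $\omega$ of $\{\zeta_\e\neq0\}$ misses $\partial G_0$. Then $\zeta_\e1_\omega$ is a null vector of the nonnegative second variation. It therefore solves the linearized equation, and it vanishes on an open set. This contradicts analyticity and proves the claim.

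Consequently $\cV_\e$ is defined on a fixed disc $B_r$. It converges to $\cV$ uniformly there, and smoothly away from $0$.

Suppose that $u$ agrees with a copy of $U$ near a noncritical point of $G$. By Proposition \ref{ident} it also does so near a point of $\partial G$, because the copy takes arbitrarily small values. At that point $s$ has the same constant value and $\nabla s=0$. Hence, if the minimum principle fails, Proposition \ref{smooth} shows that all minimum points lie in $Z(u)$. Also, if $\nabla s\ne0$ on $\partial G$, the critical points of $s$ outside $Z(u)$ are isolated.

Choose a small smooth neighborhood $G_1\Subset G$ of $Z(u)\cap G$ on which $|\nabla v|<r/2$. For the proof of \eqref{deg}, choose it so that $\nabla s\ne0$ on $\partial G_1$. Let $v_\e$ be given by Proposition \ref{regul}. The functions $s_\e=v_\e/\cV_\e(\nabla v_\e)$ converge to $s$ uniformly in $G_1$, and in $C^1$ near $\partial G_1$. By Proposition \ref{smooth} they satisfy both conclusions on $G_1$, and so does $s$. In particular the minimum points of $s$ cannot all lie in $Z(u)$. Adding \eqref{deg} for $G_1$ and for $G\setminus\overline{G_1}$ finishes the proof.
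\end{proof}

\begin{prop}\label{sign}
Let $U$ be a model in a regular domain $K$. Let $u$ solve \eqref{LE} near the boundary of a regular domain $\Omega$ and vanish on it. Then $s$ is $C^1$ up to $\partial\Omega$. At a boundary point with normal angle $\theta$ where $s_\tau=0$, the derivative $s_\nu$ has the sign of
$$
\frac{d\mu_U}{d\mu_u}(\theta)-s^{m-1}.
$$
\end{prop}

\begin{proof}
The fitted copy is determined by the equations
$$
u=s^{-1/k}U(X),\qquad\nabla u=s^{-1-1/k}\nabla U(X).
$$
Their right sides map $(0,\infty)\times\partial K$ bijectively onto $\{0\}\times(\R^2\setminus\{0\})$. By \eqref{bd}, the Jacobian in $(s,X)$ does not vanish there. Thus $s$ and $X$ are $C^1$ up to $\partial\Omega$.

Let $\tilde U$ be the copy fitted at a boundary point, $\tilde\kappa$ the curvature of its boundary, and $N=D^2u-D^2\tilde U$. Differentiate the two equations in a direction $a$. The first gives $s\,\partial_aX=a+\beta\tau$ for some $\beta$. The second then gives
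$$
Na=(1+1/k)\,g\,s^{-1}(\partial_as)\,\nu+\beta D^2\tilde U\tau .
$$
Choose $\xi\in\nu+\R\tau$ orthogonal to $D^2\tilde U\tau$. Then $N\xi=(1+1/k)gs^{-1}\nabla s$. If $s_\tau=0$, the form $N$ is diagonal in the basis $\xi,\tau$. Its entries are a positive multiple of $s_\nu$ and $N_{\tau\tau}=-g(\kappa-\tilde\kappa)$. By \eqref{bd}, $N$ is zero or indefinite, so $s_\nu$ has the sign of $\kappa-\tilde\kappa$. Finally, $\kappa/\tilde\kappa=d\mu_{\tilde U}/d\mu_u=s^{1-m}d\mu_U/d\mu_u$.
\end{proof}

\section{Ground states with prescribed flux}

We solve a Minkowski problem by minimization, in the manner of \cite{Je,CF,BC}. A finite measure $\mu\ge0$ on the circle is \emph{admissible} if $\int\nu\,d\mu=0$ and $\mu$ is not concentrated on two antipodal points. It is \emph{regular} if, in addition, it has a positive H\"older continuous density. For a convex domain $K$ put
$$
\mathcal I(w)=\max_{t>0}\Phi_0(tw)=\frac1m\Big(\frac{\|\nabla w\|_p}{\|w\|_\gamma}\Big)^m,\quad E(K)=\min_{W_0^{1,p}(K)\setminus\{0\}}\mathcal I,\quad M_\mu(K)=\int h_K\,d\mu .
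$$
We say that $(K,U)$ is \emph{$\mu$-optimal} if $K$ minimizes $E+M_\mu$ among bounded convex domains and $U$ is a ground state of $K$. Since $E(sK)=s^{2-m}E(K)$, a copy of scale $s$ of such a pair is $s^{1-m}\mu$-optimal.

\begin{lem}\label{opt}
If $\mu$ is regular, a $\mu$-optimal pair exists. For each such pair, $K$ is regular, $\mu_U=\mu$ and $U$ is a model.

Let regular measures $\mu_n$ converge weakly to an admissible $\mu$, and let $(K_n,U_n)$ be $\mu_n$-optimal. After translations, a subsequence converges to a $\mu$-optimal pair $(K,U)$, in the Hausdorff distance and in $C^1_{\rm loc}(K)$. Moreover $U$ is a model.
\end{lem}

We postpone the proof until the end of the section.

\begin{prop}\label{mink}
Let $\mu$ be regular, $K$ a bounded convex domain and $R\subset K$ compact. Let $u\in W_0^{1,p}(K)\cap L^\infty$ solve \eqref{LE} in $K\setminus R$. Suppose that \eqref{stress} holds for all $\xi\in C^1_c(\R^2\setminus R)$. Then $K$ is regular and $\mu_u=\mu$.
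\end{prop}

\begin{proof}
Near $\partial K$ the tensor $T(u)$ is bounded and divergence free. Replacing $\xi$ by $(1-d/\delta)_+\xi$ and letting $\delta\to0$, we bound the left side of \eqref{stress} by $C\int_{\partial K}|\xi|$. So the image of $\nu\,d\mu$ under $x_K$ is bounded by a multiple of arclength.

A corner would give this image an atom. Hence $\partial K$ is $C^1$, and the image of $\mu$ is itself bounded by a multiple of arclength. It follows that $\theta$ is a Lipschitz function of arclength. Then $u$ is $C^{1,\alpha}$ up to $\partial K$ and $g>0$. Now \eqref{stress} says that $\frac{p-1}pg^p=\kappa\,d\mu/d\theta$, so $\kappa$ is positive and H\"older continuous.
\end{proof}

In the next two propositions $(K,U)$ is $\mu$-optimal, $K$ is regular and $\mu=\mu_U$. Let $\cA$ be the Hessian of $|y|^p/p$ at $y=\nabla U$. For a function $\phi$ on $\overline K$ put $\eta_\phi=\phi/g$ on $\partial K$, and define
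\begin{align*}
\cQ(\phi)&=\int_K\big(\cA\nabla\phi\cdot\nabla\phi-f'(U)\phi^2\big)+\frac1p\int_0^{2\pi}g^p\big((p-1)(\eta_\phi')^2+\eta_\phi^2\big)\,d\theta,\\
\ell(\phi)&=(\gamma-p)\int_Kf(U)\phi+(p-1)\int_{\partial K}g^p\eta_\phi .
\end{align*}
Both are continuous for the norm given by
$$
\int_K\big(|\nabla U|^{p-2}|\nabla\phi|^2+U^{\gamma-2}\phi^2\big)+\|\phi\|^2_{H^1(\partial K)} .
$$
Let $\cX$ be the closure of the functions in $W^{1,p}(K)\cap L^\infty$ which have finite norm and are $C^1$ near $\partial K$. By smoothing near $\partial K$, it contains all Lipschitz functions of finite norm.

\begin{prop}\label{second}
If $\phi\in\cX$, $\ell(\phi)=0$ and $\cQ(\phi)\le0$, then $\cQ(\phi,\psi)=0$ for all $\psi\in\cX$.
\end{prop}

\begin{proof}
It suffices to prove $\cQ+C\ell^2\ge0$ on the dense class above. Extend $U$ and $\phi$ across $\partial K$ as $C^2$ and $C^1$ functions, and put $w_t=(U+t\phi)_+$. Write $\eta=\eta_\phi$. The support of $w_t$ is bounded by the normal graph over $\partial K$ of
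$$
r_t=t\eta+t^2r_2+o(t^2),\qquad g\,r_2=\tfrac12U_{\nu\nu}\eta^2+\phi_\nu\eta .
$$
Its convex hull $K_t$ has support function $h_K+r_t+\frac12t^2\kappa(\eta')^2+o(t^2)$. Thus
$$
M_\mu(K_t)-M_\mu(K)=\frac{p-1}p\int_{\partial K}g^pr_t+\frac{p-1}{2p}\,t^2\int g^p(\eta')^2d\theta+o(t^2).
$$
At signed normal distance $r=O(t)$ from $\partial K$, the area element is $1+\kappa r$ and
$|\nabla(U+t\phi)|=g-rU_{\nu\nu}-t\phi_\nu+o(t)$. Integrating over $K$ and over the strip $r\in(0,r_t)$, with its sign, gives
\begin{align*}
\Phi_0(w_t)-\Phi_0(U)={}&\frac{t^2}2\int_K\big(\cA\nabla\phi\cdot\nabla\phi-f'(U)\phi^2\big)\\
&+\int_{\partial K}g^p\Big(-t\eta+\frac{r_t}p-t^2r_2+\frac{t^2\kappa\eta^2}{2p}\Big)+o(t^2).
\end{align*}
The expansion inside $K$ follows from dominated convergence and $|Z(U)|=0$. The two increments add up to $\frac12t^2\cQ(\phi)+o(t^2)$.

Moreover $\|\nabla w_t\|_p^p-\|w_t\|_\gamma^\gamma=-t\ell(\phi)+o(t)$. Hence $\mathcal I(w_t)\le\Phi_0(w_t)+Ct^2\ell(\phi)^2+o(t^2)$, and optimality gives the inequality.
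\end{proof}

The next proof counts nodal domains, as \cite{CC} does for stable solutions. Here the boundary term of $\cQ$ lets us also use a nodal domain that reaches $\partial K$.

\begin{prop}\label{model}
$U$ is a model.
\end{prop}

\begin{proof}
Suppose $\det D^2V(x_0)=0$ at a point outside $Z(U)$. The function $\zeta$ of Proposition \ref{degen} is, up to sign, $kU^{-k-1}$ times
$$
z=(\alpha x-a)\cdot\nabla U+\alpha U/k,\qquad\alpha\ge0,\quad(\alpha,a)\neq0 .
$$
On the boundary, $\eta_z=a\cdot\nu-\alpha h_K\not\equiv0$. Since $K\setminus Z(U)$ is connected, $z\not\equiv0$ near $x_0$. So $\{z\ne0\}$ has at least three components in $\overline K$. The set $\{\eta_z<0\}$ is connected or empty, because its complement is cut out by a convex cone. Thus at least two components $\omega_1,\omega_2$ do not meet $\{\eta_z<0\}$.

By \eqref{reg} we may differentiate the equation, which gives $-\dv(\cA\nabla z)=f'(U)z$ in distributions in $K$. From \eqref{bd} and $\alpha x-a=-\eta_z\nu-\eta_z'\tau$ we get
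$$
z_\nu=-\alpha(1+1/k)g-\frac{\kappa g\,\eta_z}{p-1}+\kappa g'\eta_z'\quad\text{on }\partial K .
$$
Integrating by parts, and using $\eta_z''+\eta_z=-\alpha/\kappa$, we obtain
\begin{equation}\label{Qz}
\cQ(z,\psi)=-\alpha(m-1)\int\eta_\psi\,d\mu
\end{equation}
for Lipschitz $\psi$ of finite norm.

Define $z_\delta$ by replacing $\nabla U$ with $(1-\delta/|\nabla U|)_+\nabla U$ in the formula for $z$. These functions are Lipschitz, and by \eqref{reg} they converge to $z$ uniformly and in norm. Hence the Lipschitz functions $(|z_\delta|-C\delta)_+1_{\omega_i}$ converge in norm to $|z|1_{\omega_i}$. So $z_i=z1_{\omega_i}$ lies in $\cX$, and \eqref{Qz} gives
$$
\cQ(z_i)=\cQ(z,z_i)\le0,\qquad\cQ(z_1,z_2)=0 .
$$
Choose a nontrivial combination $\phi$ of $z_1,z_2$ with $\ell(\phi)=0$. By Proposition \ref{second}, $\phi$ solves the linearized equation in $K\setminus Z(U)$. It vanishes on a third component, which contradicts analyticity.

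So $\det D^2V\neq0$ on the connected set $K\setminus Z(U)$. Near $\partial K$ we have $D^2V>0$ by \eqref{bd}, and hence $D^2V>0$ on all of $K\setminus Z(U)$. Along any line, the derivative of $V$ is continuous and is locally increasing wherever it is nonzero. It is therefore nondecreasing, and $V$ is convex.
\end{proof}

\begin{proof}[Proof of Lemma \ref{opt}]
The functional $M_\mu$ is invariant under translations, and $M_\mu(K)\ge c\operatorname{diam}K$ with $c=\min_{|e|=1}\int(e\cdot\nu)_+d\mu>0$. By the Sobolev inequality, $E(K)\to\infty$ as $|K|\to0$. By monotonicity and scaling, $E$ is continuous in the Hausdorff distance. Blaschke's theorem therefore gives a minimizer.

Let $\mu$ be regular. Compare $(K,U)$ with $U\circ({\rm id}+t\xi)^{-1}$ on the convex hull of $({\rm id}+t\xi)K$. At $t=0$ the derivative of $\mathcal I$ is $-\int T(U):D\xi$. For almost every $\theta$, the derivative of the support function is $\xi(x_K(\theta))\cdot\nu$. This gives \eqref{stress}, and Propositions \ref{mink} and \ref{model} apply.

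The bounds above are uniform along $\mu_n$. So a subsequence converges to a $\mu$-optimal pair, and $V$ is convex. If $D^2V$ were degenerate at a point outside $Z(U)$, Proposition \ref{degen}(i) would give $\zeta\equiv0$ near that point, hence in all of $K$. Evaluating at a minimum point of $V$ gives $\alpha=0$. Then $e\cdot\nabla V\equiv0$, which is impossible.
\end{proof}

\section{Uniqueness for $\lambda=0$}

\begin{lem}\label{unique}
In any bounded convex domain $\Omega$, problem $(P_0)$ has exactly one positive solution $U$, and $U$ is a model. If $\Omega$ is regular, $(\Omega,U)$ is $\mu_U$-optimal.
\end{lem}

The proof follows two propositions. We assume $0\in\Omega$ and extend functions by zero outside their domains. Let $u$ solve $(P_0)$. By Proposition \ref{radial},
\begin{equation}\label{mono}
x\cdot\nabla u+u/k<0\quad\text{near }\partial\Omega .
\end{equation}
Thus $Z(u)$ is compact, and $\{u=\delta\}$ is a smooth Jordan curve for small $\delta>0$.

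\begin{prop}\label{rigid}
Let $u$ solve $(P_0)$ in $\Omega$, and let $R\subset\Omega$ be compact. Let $\Omega_n\to\Omega$ be regular domains. Let $w_n$ solve \eqref{LE} in $\Omega_n\setminus R$, vanish on $\partial\Omega_n$, and converge to $u$ uniformly outside $R$. Let $(K_n,U_n)\to(K,U)$ be as in Lemma \ref{opt}, and suppose that $d\mu_{U_n}/d\mu_{w_n}\to1$ uniformly. Then $u$ is a copy of $U$.
\end{prop}

\begin{proof}
Suppose not. Let $s$ and $s_n$ be the scales \eqref{s} for the pairs $(u,U)$ and $(w_n,U_n)$. By Propositions \ref{ident} and \ref{smooth}, $s$ has only isolated critical points outside $Z(u)$, and no local minimum there.

Choose $\delta$ so small that $\Gamma=\{u=\delta\}$ encloses $R\cup Z(u)$ and $(\max U/2\delta)^k>2$. We may also assume $\nabla s\neq0$ on $\Gamma$. Proposition \ref{cross} gives $\deg(\nabla s,\Gamma)\le-1$. Let $\Gamma'=\{u=\delta/2\}$. Since $s_n\to s$ in $C^1$ near $\Gamma\cup\Gamma'$, for large $n$ we have
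\begin{equation}\label{inner}
\deg(\nabla s_n,\Gamma)\le-1,\qquad\deg(\nabla w_n,\Gamma)=1 .
\end{equation}

\emph{Step 1: $\min_\Gamma s>1$.} By Proposition \ref{cross} and the absence of local minima on $\Gamma$, we have $\min_{\Gamma'}s<\min_\Gamma s$. The same holds for $s_n$ when $n$ is large. So the minimum of $s_n$ over the closed annulus $D_n$ between $\Gamma$ and $\partial\Omega_n$ is attained on $\partial\Omega_n$. At that point $(s_n)_\tau=0$ and $(s_n)_\nu\le0$. Proposition \ref{sign} gives $s_n\ge1-o(1)$ in $D_n$. Hence $\min_\Gamma s>\min_{\Gamma'}s\ge1$.

\emph{Step 2: the outer degree.} Fix $1<t_1<t_2<\min(2,\min_\Gamma s)$, and let $n$ be large. At a critical point of $w_n$ in $D_n$ we have $s_n=(\max U_n/w_n)^k>2$. Choose $t\in(t_1,t_2)$ which is a regular value of $s_n$ and of $s_n|_{\partial\Omega_n}$. Let $G$ be the union of the inside of $\Gamma$ and the set $\{x\in D_n:s_n\ge t\}$, with all holes filled in. It is bounded by $j\ge1$ disjoint Jordan curves. These consist of arcs of $\{s_n=t\}$ and arcs of $\partial\Omega_n$, which meet transversally.

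On arcs of the first kind, $-\nabla s_n$ points along the outer normal of $G$. On arcs of the second kind $s_n\ge t_1>1$. There, by Proposition \ref{sign}, $-\nabla s_n$ is neither zero nor directed along the inner normal. At a corner the outer normal turns by less than $\pi$, starting from or ending at the direction of $-\nabla s_n$. Therefore $\deg(\nabla s_n,\partial G)=j$. All critical points of $w_n$ in $D_n$ lie in $G$, so $\deg(\nabla w_n,\partial G)=1$.

Apply Proposition \ref{cross} to the part of $G$ outside $\Gamma$, after moving its boundary slightly into $\Omega_n$. With \eqref{inner} it gives
$$
j+1\le j-\deg(\nabla s_n,\Gamma)\le-(1-1)=0,
$$
a contradiction.
\end{proof}

\begin{prop}\label{all}
Let $u$ solve $(P_0)$ in $\Omega$. There are an admissible measure $\mu$ and regular measures $\mu_n\to\mu$ such that $(\Omega,u)$ is a limit of $\mu_n$-optimal pairs. In particular $u$ is a ground state and a model.
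\end{prop}

\begin{proof}
Let $R=\{u\ge\delta\}$ with $\delta$ small. By \eqref{mono}, the copies $u_{t,0}$ with $t<1$ satisfy $u_{t,0}\le u$ outside $R$. Choose smooth regular domains with $t_n\Omega\subset\Omega_n\subset\Omega$ and $t_n\uparrow1$. Monotone iteration gives solutions $w_n$ of \eqref{LE} in $\Omega_n\setminus R$ with
$$
w_n=u\text{ on }\partial R,\qquad w_n=0\text{ on }\partial\Omega_n,\qquad u_{t_n,0}\le w_n\le u .
$$
Thus $w_n\to u$ uniformly. Barriers at supporting lines bound $\nabla w_n$ uniformly near $\partial\Omega_n$. So a subsequence of $\mu_{w_n}$ converges weakly to some $\mu$. In \eqref{stress} take $\xi$ constant near $\partial\Omega$ and zero near $R$, and pass to the limit. Since $\dv T(u)=0$ in $\Omega$, we get $\int\nu\,d\mu=0$.

Suppose that $\mu$ is concentrated on $\{\pm e\}$, or is zero. Take a small disc $D$ centered at a point of $\partial\Omega$ outside the two faces with normals $\pm e$. The normals of $\partial\Omega_n\cap D$ stay away from $\pm e$, so $\int_{\partial\Omega_n\cap D}|\nabla w_n|^p\to0$. Passing to the limit in the equation for $w_n$, we find that $u$, extended by zero, is a nonnegative weak solution in $D$. This contradicts Harnack's inequality. Hence $\mu$ is admissible.

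The matrix $\int\nu\otimes\nu\,d\mu$ is invertible. So there are vectors $b_n\to0$ for which $\mu_n=(1+b_n\cdot\nu)\mu_{w_n}$ satisfies $\int\nu\,d\mu_n=0$. These measures are regular. By Lemma \ref{opt} and Proposition \ref{rigid}, $u$ is a copy of a limit of $\mu_n$-optimal pairs. Multiplying all the measures by a constant completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{unique}]
A ground state exists. Let $u_1,u_2$ be two solutions, and take $\mu_n,\mu$ from Proposition \ref{all} for $u_1$. Both solutions are ground states of $\Omega$, so $(\Omega,u_2)$ is also $\mu$-optimal. We shall approximate $u_2$ using the same measures $\mu_n$.

Fix a closed disc $R\subset\Omega\setminus Z(u_2)$. Minimize
$$
\mathcal I(w)+M_{\mu_n}(K)+\int_R(w-u_2)^2
$$
over bounded convex domains $K$ and $w\in W_0^{1,p}(K)$ with $\|w\|_\gamma=\|u_2\|_\gamma$. Comparison with $(\Omega,u_2)$ shows that the infimum tends to $\min(E+M_\mu)$. The last term is therefore small along minimizing sequences, which forces $K$ to meet $R$. As in Lemma \ref{opt}, minimizers $(\Omega_n,w_n)$ with $w_n\geq0$ exist for large $n$.

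A subsequence converges, in the Hausdorff distance and in $W^{1,p}$, to a pair $(K,w)$. Here $w$ is a multiple of a ground state of $K$, and $w=u_2$ on $R$. The equation on $R$ shows that the multiple is $1$. So $(K,w)=(\Omega,u_2)$ by Proposition \ref{ident}.

The Euler--Lagrange equation is
$$
-a_n\Delta_pw_n=b_nw_n^{\gamma-1}-2\cdot1_R(w_n-u_2),\qquad a_n=\|\nabla w_n\|_p^{m-p}/\|u_2\|_\gamma^m\to1 .
$$
Testing with $w_n$ gives $b_n\to1$. The estimates recalled in Section 2 give $w_n\to u_2$ uniformly, and $w_n>0$ in $\Omega_n\setminus R$. Put $t_n=(b_n/a_n)^{1/(\gamma-p)}$. Then $t_nw_n$ solves \eqref{LE} in $\Omega_n\setminus R$. Domain variations supported outside $R$, with the same Lagrange multiplier $b_n$, show that $t_nw_n$ satisfies \eqref{stress} with the measure $t_n^pa_n^{-1}\mu_n$. By Proposition \ref{mink}, $\Omega_n$ is regular and this measure is the flux measure of $t_nw_n$.

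Proposition \ref{rigid} now shows that $u_2$ is a copy of $u_1$. They have the same bounded domain, so $u_1=u_2$.

Finally let $\Omega$ be regular. The measure $\mu_U$ is regular by \eqref{stress}. Proposition \ref{rigid}, with constant sequences, shows that $U$ is a copy of a $\mu_U$-optimal solution. The two flux measures coincide, so the scale is $1$.
\end{proof}

\section{The number of solutions near $\lambda=0$}

Here $\Omega$ is regular and $U$ is the solution of $(P_0)$. By Proposition \ref{point}, $Z(U)$ is a single point $x_0$.

\begin{lem}\label{two}
For small $\lambda>0$, problem \eqref{P} has at most two positive solutions. As $\lambda\downarrow0$, at most one of them is near $0$, at most one is near $U$ in $C^1(\overline\Omega)$, and there are no others.
\end{lem}

The main step is local uniqueness near $U$.

\begin{prop}\label{local}
Let $\lambda_n\downarrow0$, and let $u_n,\tilde u_n$ solve $(P_{\lambda_n})$ and converge to $U$ in $C^1(\overline\Omega)$. Then $u_n=\tilde u_n$ for large $n$.
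\end{prop}

\begin{proof}
Suppose $\e_n=\|u_n-\tilde u_n\|_\infty>0$ along a subsequence. Put $\phi_n=(u_n-\tilde u_n)/\e_n$ and $f_n(t)=\lambda_nt^{q-1}+t^{\gamma-1}$. Subtracting the equations gives
$$
-\dv(\cA_n\nabla\phi_n)=c_n\phi_n,\qquad0\le c_n\le Cd^{\,q-2},
$$
where $\cA_n\to\cA$ locally uniformly in $\overline\Omega\setminus\{x_0\}$ and $c_n\to f'(U)$ pointwise. Since $q>1$, near $\partial\Omega$ the right side is the divergence of a bounded field. By the De Giorgi and Schauder estimates, a subsequence converges to some $\phi$, locally uniformly in $\overline\Omega\setminus\{x_0\}$ and smoothly in $\Omega\setminus\{x_0\}$. The limit is bounded, vanishes on $\partial\Omega$, and solves the linearized equation outside $x_0$.

We have $\phi\not\equiv0$. Indeed, in a small disc $D$ about $x_0$ we have $f_n(u_n)\le(1+C\e_n)^{p-1}f_n(\tilde u_n)$, with $C$ independent of $D$. Compare $u_n$ with $(1+C\e_n)\tilde u_n$ plus a constant, and then exchange the two solutions. This gives
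$$
\max_{\overline D}|\phi_n|\le\max_{\partial D}|\phi_n|+C\operatorname{osc}_DU+o(1).
$$
For small $D$, the function $|\phi_n|$ is therefore at least $1/2$ somewhere outside $D$.

Testing with $\phi_n$ and using Fatou's lemma, we get $\cQ(\phi)\le0$. Also $\phi\in\cX$. Near $\partial\Omega$ this holds because $\phi$ is an $H^1$ function with zero trace. Near $x_0$, for $p\le2$ the sequence $\phi_n$ is bounded in $H^1$, so $\phi\in W^{1,p}$. For $p>2$ the weight $|\nabla U|^{p-2}$ is bounded, and logarithmic cutoffs at $x_0$ approximate $\phi$ in norm.

By convexity,
$$
p\int f_n(\tilde u_n)(u_n-\tilde u_n)\le\|\nabla u_n\|_p^p-\|\nabla\tilde u_n\|_p^p\le p\int f_n(u_n)(u_n-\tilde u_n).
$$
The middle term equals $\int(u_nf_n(u_n)-\tilde u_nf_n(\tilde u_n))$. Dividing by $\e_n$ and passing to the limit gives $p\int f(U)\phi=\gamma\int f(U)\phi$. Thus $\ell(\phi)=0$.

By Lemma \ref{unique} and Proposition \ref{second}, $\cQ(\phi,\psi)=0$ for all $\psi\in\cX$, including those which do not vanish on $\partial\Omega$. So the extension of $\phi$ by zero solves, across $\partial\Omega$, a uniformly elliptic equation in divergence form. Its potential $f'(U)1_\Omega$ is in $L^r$ for some $r>1$. Such planar equations have the unique continuation property \cite{Al}. Hence $\phi$ vanishes near $\partial\Omega$, and by analyticity $\phi\equiv0$. This is a contradiction.
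\end{proof}

\begin{proof}[Proof of Lemma \ref{two}]
By Proposition \ref{bound} and \cite{Li}, the positive solutions with $\lambda\le1$ are precompact in $C^1(\overline\Omega)$. By Lemma \ref{unique}, their only limits as $\lambda\downarrow0$ are $0$ and $U$. Proposition \ref{local} handles the second limit.

If $L=\max u$ is small, comparison with a solution of $-\Delta_pw={\rm const}$ gives $L^{p-q}\le C(\lambda+L^{\gamma-q})$. Hence $L\le C\lambda^{1/(p-q)}$. For small $\lambda$, the function $\lambda t^{q-p}+t^{\gamma-p}$ is strictly decreasing on $(0,C\lambda^{1/(p-q)}]$. By the D\'iaz--Sa\'a inequality \cite{DiS}, there is at most one such solution.
\end{proof}

\section{Proof of Theorem \ref{THM}}

\begin{proof}
\textbf{(i)} This follows from Lemma \ref{unique} and Proposition \ref{point}.

\textbf{(ii)} For small $\lambda$, the Nehari manifold of $\Phi_\lambda$ has two parts $\mathcal N_\lambda^\pm$, distinguished by the sign of the second derivative of $t\mapsto\Phi_\lambda(tu)$ at $t=1$. By \cite{Il} or \cite[Section 3]{SM}, $\Phi_\lambda$ has positive minimizers $u_\lambda\in\mathcal N_\lambda^+$ and $w_\lambda\in\mathcal N_\lambda^-$, and both solve \eqref{P}. They satisfy $\|\nabla u_\lambda\|_p\le C\lambda^{1/(p-q)}$ and $\|\nabla w_\lambda\|_p\ge c$. By Lemma \ref{two}, there are no other positive solutions, $u_\lambda\to0$ and $w_\lambda\to U$.
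\end{proof}

\appendix
\section{}

\begin{prop}\label{radial}
Let $u$ solve $(P_0)$ in a bounded convex domain $\Omega\ni0$. Then $-x\cdot\nabla u/u\to+\infty$ as $x\to\partial\Omega$.
\end{prop}

\begin{proof}
Let $x_n\to\bar x\in\partial\Omega$, $d_n=d(x_n)$ and $e=-\bar x$. Along a subsequence, $(\Omega-x_n)/d_n$ converges to a convex domain $D\neq\R^2$. This domain is mapped into itself by all translations in an open cone around $e$, so it is a Lipschitz epigraph in the direction $e$.

The functions $h_n(y)=u(x_n+d_ny)/u(x_n)$ solve $-\Delta_ph_n=c_nh_n^{p-1}$ with $c_n\to0$ uniformly. Harnack's inequality and the boundary H\"older estimate give a uniform Carleson estimate, by the argument of \cite{CFMS}. So a subsequence converges to a positive $p$-harmonic function $h$ in $D$, with $h=0$ on $\partial D$ and $h(0)=1$.

Perform the same blow-up for the $p$-capacitary potential of $\Omega\setminus\overline{B_r}$, with $r$ small. This potential is nonincreasing along rays, by comparison with its dilates. Its limit $\tilde h$ therefore has the properties of $h$ just listed, and $e\cdot\nabla\tilde h\ge0$.

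By \cite[Theorem 2]{LN}, if two positive $p$-harmonic functions vanish on a Lipschitz boundary in a ball of radius $L$ centered on it, the logarithm of their ratio oscillates by at most $C(\rho/L)^\alpha$ in the concentric ball of radius $\rho\le L/C$. Letting $L\to\infty$ gives $h=\tilde h$.

The gradient of a planar $p$-harmonic function is quasiregular \cite{BI}, hence open or constant. So either $e\cdot\nabla h>0$ everywhere or $e\cdot\nabla h\equiv0$. The latter would force $h\equiv0$. Thus
$-x_n\cdot\nabla u(x_n)/u(x_n)=-x_n\cdot\nabla h_n(0)/d_n\to+\infty$.
\end{proof}

The next statement is related to the results of \cite{BMS} on quasiconcave solutions. We give a direct proof.

\begin{prop}\label{point}
A model $U$ has exactly one critical point.
\end{prop}

\begin{proof}
Otherwise $Z(U)$ is a segment, which we place on the $x_1$-axis with $0$ in its interior. Outside $Z(U)$ write $\nabla U=-g\nu(\theta)$. The level curves have curvature $\theta_\tau>0$. Put
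$$
z=\max U-U,\qquad P=\frac{p-1}pg^p+\frac{U^\gamma}\gamma,\qquad P_0=\frac{(\max U)^\gamma}\gamma,\qquad p'=\frac p{p-1}.
$$
The equation and the symmetry of $D^2U$ give $P_\nu=-g^p\theta_\tau$ and $P_\tau=(p-1)g^p\theta_\nu$. So $P$ increases along the gradient flow, and $P<P_0$ outside $Z(U)$. It follows that $g^p\le Cz$ near $Z(U)$, and hence $g^p\le C|x_2|^{p'}$ near $0$.

The same identities give $LP=0$, where
$$
L=\dv\Big(g^{-p}\big(\nu\otimes\nu+\tfrac1{p-1}\tau\otimes\tau\big)\nabla\,\cdot\,\Big).
$$
Let $\beta=1+3/(2p')$. Using $\theta_\tau>0$ we compute
$$
L(z^\beta)\ge\beta z^{\beta-2}g^{2-2p}\big((\beta-1)g^p-zf(U)\big).
$$
Let $0<c\le1$. Where $P+cz^\beta>P_0$ we have $g^p\ge p'(zf(U)-z^\beta)$. So $L(z^\beta)>0$ there if $z<\delta$, for a small $\delta$ independent of $c$. Choose $c$ with $P+cz^\beta\le P_0$ on $\{z=\delta\}$. The maximum principle then gives $P_0-P\ge cz^\beta$ in $\{z<\delta\}$.

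Fix a nonzero smooth cutoff $\chi(x_1)$ supported near $0$. For small $x_2\ge0$ put
$$
W(x_2)=\int\chi^2(P_0-T_{22})\,dx_1,\qquad\text{where}\quad P_0-T_{22}=P_0-P+g^p\nu_1^2 .
$$
Since $\dv T=0$ and $T_{12}=g^p\nu_1\nu_2$,
$$
|W'|=2\Big|\int\chi\chi'T_{12}\,dx_1\Big|\le Cx_2^{p'/2}\sqrt W .
$$
As $W(0)=0$, this gives $W\le Cx_2^{p'+2}$.

On the other hand, integrate \eqref{LE} against $\chi^2$ over the strip of height $x_2$. This gives $\int\chi^2g^{p-1}dx_1\ge cx_2-Cx_2^2$. Since $g^{p-1}\le Cz^{1/p'}$, Jensen's inequality yields
$$
W\ge c\int\chi^2z^\beta dx_1\ge cx_2^{\beta p'}=cx_2^{p'+3/2}.
$$
The two bounds are incompatible for small $x_2$.
\end{proof}

\begin{prop}\label{bound}
If $\Omega$ is regular, the positive solutions of \eqref{P} with $0\le\lambda\le1$ are uniformly bounded.
\end{prop}

\begin{proof}
Otherwise, rescaling at maximum points gives a bounded solution $u$ of \eqref{LE} either in $\R^2$, or in $\{x_2>0\}$ with zero boundary values. The first case is excluded by the Liouville theorems of \cite{SZ}.

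In the second case, these theorems and the doubling argument of \cite{PQS} give $|T(u)|\le C(1+x_2)^{-m}$. Test $\dv T=0$ with $\chi(x/L)e_2$, where $\chi$ is a cutoff. We obtain
\begin{equation}\label{half}
\int_{|x_1|<L}g^p\,dx_1\le\frac CL\int_{|x_1|<2L}\int_0^\infty|T|\,dx_2\,dx_1\le C .
\end{equation}
As $g$ is uniformly continuous, $g\to0$ at infinity. By compactness and Hopf's lemma, the horizontal translates of $u$ tend to zero locally in $C^1$. Dominated convergence gives $\int_0^\infty|T|\,dx_2\to0$ as $|x_1|\to\infty$. So the middle term of \eqref{half} tends to zero as $L\to\infty$. Thus $g\equiv0$, which contradicts Hopf's lemma.
\end{proof}

\begin{table}[h]
\centering
\begin{tabular}{|l|l|}
\hline
$k$, $m$, ground state, regular domain & Section 1\\ \hline
$Z(u)$, $T(u)$, $\mu_u$, copy, model, $\cV$, $s$ & Section 2\\ \hline
admissible and regular measures, $\mu$-optimal pair & Section 3\\ \hline
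$\mathcal I$, $E$, $M_\mu$, $\cA$, $\cQ$, $\ell$, $\cX$ & Section 3\\ \hline
\end{tabular}
\caption{Where the notation is introduced}
\end{table}

\begin{thebibliography}{99}
\bibitem{AY} Adimurthi, S. L. Yadava, Arch. Rational Mech. Anal. 127 (1994), 219--229.
\bibitem{Al} G. Alessandrini, \emph{Strong unique continuation for general elliptic equations in 2D}, J. Math. Anal. Appl. 386 (2012), 669--676.
\bibitem{ABC} A. Ambrosetti, H. Brezis, G. Cerami, J. Funct. Anal. 122 (1994), 519--543.
\bibitem{BC} D. Bartolucci, P. Cosentino, R. Dutta, P.-D. Thizy, \emph{Uniqueness of positive solutions of the planar Lane--Emden equation on bounded convex domains}, arXiv:2612.01713.
\bibitem{BI} B. Bojarski, T. Iwaniec, Banach Center Publ. 19 (1987), 25--38.
\bibitem{BMS} W. Borrelli, S. Mosconi, M. Squassina, \emph{Uniqueness of the critical point for solutions to some $p$-Laplace equations in the plane}, arXiv:2201.12788.
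\bibitem{BF} L. Brasco, G. Franzina, \emph{An overview on constrained critical points of Dirichlet integrals}, Rend. Semin. Mat. Univ. Politec. Torino 78 (2020).
\bibitem{BL} L. Brasco, E. Lindgren, \emph{Uniqueness of extremals for some sharp Poincar\'e--Sobolev constants}, arXiv:2201.03394.
\bibitem{CC} X. Cabr\'e, S. Chanillo, Selecta Math. 4 (1998), 1--10.
\bibitem{CFMS} L. Caffarelli, E. Fabes, S. Mortola, S. Salsa, Indiana Univ. Math. J. 30 (1981), 621--640.
\bibitem{CL} H.-G. Chen, P. Luo, S. Peng, F. Zhong, Y. Zhou, \emph{Uniqueness of positive solutions of the Lane--Emden equation in smooth convex planar domains}, arXiv:2611.39692.
\bibitem{CM} A. Cianchi, V. Maz'ya, Arch. Ration. Mech. Anal. 229 (2018), 569--599.
\bibitem{CF} A. Colesanti, M. Fimiani, Indiana Univ. Math. J. 59 (2010), 1013--1039.
\bibitem{DS} L. Damascelli, B. Sciunzi, J. Differential Equations 206 (2004), 483--515.
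\bibitem{Da} E. N. Dancer, J. Differential Equations 74 (1988), 120--156.
\bibitem{DiS} J. I. D\'iaz, J. E. Sa\'a, C. R. Acad. Sci. Paris S\'er. I Math. 305 (1987), 521--524.
\bibitem{GM} J. A. G\'alvez, P. Mira, J. Differential Geom. 116 (2020), 459--480.
\bibitem{GPM} J. Garc\'ia Azorero, I. Peral, J. Manfredi, Commun. Contemp. Math. 2 (2000), 385--404.
\bibitem{HL} R. Hynd, E. Lindgren, \emph{Extremal functions for Morrey's inequality in convex domains}, arXiv:1609.08186.
\bibitem{Il} Y. Il'yasov, Nonlinear Anal. 61 (2005), 211--236.
\bibitem{Je} D. Jerison, Adv. Math. 122 (1996), 262--279.
\bibitem{LN} J. Lewis, K. Nystr\"om, Ann. of Math. 172 (2010), 1907--1948.
\bibitem{Li} G. Lieberman, Nonlinear Anal. 12 (1988), 1203--1219.
\bibitem{Lin} C.-S. Lin, Manuscripta Math. 84 (1994), 13--19.
\bibitem{Mi} P. Mira, J. Differential Equations 264 (2018), 6994--7005.
\bibitem{PQS} P. Pol\'a\v cik, P. Quittner, Ph. Souplet, Duke Math. J. 139 (2007), 555--579.
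\bibitem{SZ} J. Serrin, H. Zou, Acta Math. 189 (2002), 79--142.
\bibitem{SM} K. Silva, A. Macedo, \emph{Local minimizers over the Nehari manifold for a class of concave-convex problems with sign changing nonlinearity}, arXiv:1706.06686.
\bibitem{Ta} M. Tang, Proc. Roy. Soc. Edinburgh Sect. A 133 (2003), 705--717.
\bibitem{To} P. Tolksdorf, J. Differential Equations 51 (1984), 126--150.
\bibitem{Tr} N. Trudinger, Comm. Pure Appl. Math. 20 (1967), 721--747.
\bibitem{Va} J. L. V\'azquez, Appl. Math. Optim. 12 (1984), 191--202.
\end{thebibliography}

\end{document}
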